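\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\md}{\operatorname{mod}}

\begin{document}

\title{Local connectivity of rational Julia sets without puzzles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a theorem of Yoccoz type for general rational maps. Consider the set formed by the parabolic points and the $\omega$-limit sets of the recurrent critical points in the Julia set. A connected Julia set is locally connected unless this set has a cycle of components which is neither hyperbolic nor a parabolic cycle, or a family of components permuted as an adding machine. In particular, it is locally connected if each of these $\omega$-limit sets is a minimal Cantor set other than an adding machine. No invariant graph is required: the puzzle is replaced by trimmed pullbacks of small disks.
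\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a rational map of degree $d\geq2$ with connected Julia set $J(f)$. If $f$ is hyperbolic, geometrically finite or semi-hyperbolic, then $J(f)$ is locally connected \cite{M1}, \cite{TY}, \cite{CJY}, \cite{Mi}. The same holds under suitable expansion conditions \cite{Mi}. These results apply to all rational maps, but they limit the recurrence of the critical points.

For strongly recurrent critical points, the known results rest on puzzles. Yoccoz treated finitely renormalizable quadratic polynomials without indifferent cycles \cite{H}. His theorem was extended to higher degrees by Kahn and Lyubich \cite{KL2} and by Kozlovski and van Strien \cite{KS}; see also \cite{KSS}, \cite{QY}. Beyond polynomials, puzzles have been found one family at a time: for Newton maps in \cite{R}, \cite{WYZ}, \cite{DS}, and for the McMullen maps $z^n+\lambda/z^n$, $n\geq3$, by Qiu, Wang and Yin \cite{QWY}. An infinitely connected Fatou domain also provides one \cite{Z}. Each construction depends on invariant curves special to the situation. As is pointed out in \cite{QWY}, such a construction cannot be expected for a general rational map.

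In this article we dispense with the puzzle. Our only hypothesis concerns the topological dynamics on the limit sets of the critical orbits. Let
$$\Omega(f)=\{\text{parabolic periodic points}\}\cup\bigcup_c\omega(c),$$
where $c$ runs over the recurrent critical points in $J(f)$.

For a compact set $\Lambda\subset J(f)$ with $f(\Lambda)\subset\Lambda$, let $\Lambda^*$ be the space of connected components of $\Lambda$. It is compact, metrizable and totally disconnected, and $f$ acts on it. An {\it adding machine} is an infinite compact invariant set which has arbitrarily fine finite partitions into compact sets that are cyclically permuted.

\begin{defi}
The set $\Lambda$ is tame if

(T1) the union of each cycle of components of $\Lambda$ is either a hyperbolic set or a parabolic cycle;

(T2) $\Lambda^*$ contains no adding machine.
\end{defi}

These conditions exclude the two classical sources of Julia sets that are not locally connected \cite{M1}, \cite{M2}. The first rules out Cremer points and rotation domains. The second takes the place of the assumption that $f$ is not infinitely renormalizable. We prove:

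\begin{thm}\label{main}
Let $f$ be a rational map with connected Julia set. If $\Omega(f)$ is tame, then $J(f)$ is locally connected.
\end{thm}

The hardest case in the theory of puzzles is that of persistent recurrence, where $\omega(c)$ is a minimal Cantor set. In this case we obtain:

\begin{cor}\label{cantor}
Let $f$ be a rational map with connected Julia set. Suppose that for every recurrent critical point $c\in J(f)$, the set $\omega(c)$ is a minimal Cantor set and is not an adding machine. Then $J(f)$ is locally connected.
\end{cor}

There is no restriction on the number of critical points, on their orders, or on their rate of recurrence. For instance, the corollary applies to quadratic rational maps and to $z^n+\lambda/z^m$ for all exponents, including the case $n=m=2$ left out in \cite{QWY}.

Theorem \ref{main} comes from a result on pullbacks. We call $z\in J(f)$ {\it shrinking} if it has a neighborhood $U$ such that the largest diameter of a component of $f^{-n}(U)$ tends to $0$. The remaining points of $J(f)$ form a compact forward invariant set $N(f)$. It contains the parabolic periodic points, and Ma\~n\'e's theorem \cite[Theorem II]{Ma2} states that $N(f)\subset\Omega(f)$.

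\begin{thm}\label{shrink}
Let $f$ be a rational map such that $N(f)$ is contained in a tame set. Then $N(f)$ consists exactly of the parabolic periodic points. Moreover, $J(f)$ is locally connected if it is connected.
\end{thm}

The method gives two further results, which hold whatever the behavior of the critical orbits. The first is a complex counterpart of the absence of wandering intervals. The second is a counterpart of Ma\~n\'e's hyperbolicity theorem for interval maps \cite{Ma1}.

\begin{thm}\label{wander}
Let $f$ be any rational map and let $X\subset J(f)$ be a non-degenerate continuum with $\diam f^n(X)\to0$. Then the components of $\omega(X)$ form a single cycle or an adding machine.
\end{thm}

\begin{thm}\label{hyp}
For any rational map, a tame set which contains no critical point and no parabolic point is hyperbolic.
\end{thm}

Theorem \ref{main} does not contain the whole of the polynomial theory. It says nothing when a critical orbit is dense in a connected Julia set. It also leaves out the adding machines which occur without renormalization \cite{BKM}.

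Our analytic tool is the Covering Lemma of Kahn and Lyubich \cite{KL1}. The idea of using it to improve moduli along a nest is due to \cite{KL2}, \cite{KS} and \cite{QY}. In those papers the pieces of the nest are mapped properly onto one another. Ours are not: we pull back small round disks and cut away whatever leaves the next disk. The radii decrease by summable amounts, somewhat as in Przytycki's shrinking neighborhoods \cite{P}. The main point is that cutting causes only an additive error in the extremal width, and that the Covering Lemma absorbs this error. The nest itself is read off from a symbolic sequence, with no reference to the critical points.

Here is the plan of the paper.

In Section 2, we fix the notation and recall the Covering Lemma.

In Section 3, we construct `marker words' in an aperiodic sequence.

In Section 4, we define the `trimmed pieces' and prove a priori bounds for them.

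In Section 5, we prove Theorems \ref{wander} and \ref{hyp}, and show that small continua in the Julia set must grow.

In Section 6, we turn this growth into a criterion of local connectivity.

In Section 7, we complete the proofs of Theorems \ref{main} and \ref{shrink}.

\section{Preliminaries and Notations}

Distances $\sigma(\cdot,\cdot)$, diameters and derivatives refer to the spherical metric of area $4\pi$, and $D(z,r)$ is the open spherical disk. A {\it topological disk} is a simply connected hyperbolic Riemann surface. We write $z_j=f^j(z)$. The {\it pullback} of a connected set $E\ni z_n$ to $z_j$ is the component of $f^{-(n-j)}(E)$ containing $z_j$. A compact forward invariant set is {\it hyperbolic} if $\|Df^N\|\geq2$ on it for some $N$. We use two standard facts.

(F1) Given $n$ and $\delta>0$, there is $\rho>0$ such that every connected set $Z$ with $\diam f^n(Z)\leq\rho$ has $\diam Z<\delta$.

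(F2) Given $\rho>0$, there is $N$ such that $f^n(D(z,\rho))\supset J(f)$ for all $z\in J(f)$ and $n\geq N$.

\subsection{Widths}
Let $E$ be a connected, relatively compact subset of a topological disk $U$. The {\it width} $W(E,U)$ is the infimum of $\int_U|\nabla u|^2$ over the locally Lipschitz functions $u:U\to[0,1]$ which equal $1$ on $E$ and tend to $0$ at $\partial U$. It is the reciprocal of the modulus of the annulus between $\overline E$ and $\partial U$. The Gr\"otzsch inequality reads
$$W(E,U)^{-1}\geq W(E,U')^{-1}+W(U',U)^{-1},\qquad E\Subset U'\Subset U.$$

\begin{lem}\label{ball}
Given $\delta,W>0$, there is $\rho>0$ with the following property. If $Q\subset\overline{\mathbb C}$ is a topological disk with $\diam Q<1$, and $Z\subset Q$ is a continuum with $\diam Z\geq\delta$ and $W(Z,Q)\leq W$, then $D(z,\rho)\subset Q$ for all $z\in Z$.
\end{lem}

\begin{proof}
If $D(z,\rho)\not\subset Q$, then each circle about $z$ of radius between $\rho$ and $\delta/2$ meets both $Z$ and the complement of $Q$. Integrating over these circles gives $W(Z,Q)\geq c\log(\delta/2\rho)$ with an absolute constant $c>0$.
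\end{proof}

\begin{thm}[Covering Lemma \cite{KL1}]
There are an absolute constant $C_0$ and numbers $\epsilon(\eta,D)>0$, for $0<\eta\leq1$, with the following property. Let $A\Subset A'\subset U$ and $B\Subset B'\subset V$ be Jordan disks, and let $F:(U,A',A)\to(V,B',B)$ be a holomorphic branched covering between the respective disks. Suppose $\deg F|_U\leq D$ and $\deg F|_{A'}\leq D'$. If
$$\md(B'\setminus\overline B)>\eta\,\md(U\setminus\overline A)\quad\text{and}\quad\md(U\setminus\overline A)<\epsilon(\eta,D),$$
then $\md(V\setminus\overline B)\leq C_0\eta^{-1}D'^2\md(U\setminus\overline A)$.
\end{thm}

Taking $\eta=1/4$, we get in all cases
\begin{equation}\label{KL}
W(A,U)\leq\max\Big\{C(D),\ \tfrac14W(B,B'),\ 4C_0D'^2\,W(B,V)\Big\}.
\end{equation}
This remains true for arbitrary topological disks. Indeed, one can uniformize $U$ and $V$, and approximate $B$ from outside and $B'$ from inside by Jordan disks.

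\subsection{Itineraries}
Let $\Lambda$ be compact and forward invariant, and let $\pi:\Lambda\to\Lambda^*$ be the projection. A {\it partition} of $\Lambda$ is a decomposition into disjoint compact sets $\Lambda_1,\dots,\Lambda_\ell$. Partitions of $\Lambda$ correspond to partitions of $\Lambda^*$, and the latter can be taken arbitrarily fine.

If $\omega(y)\subset\Lambda$, then for large $n$ the point $y_n$ is close to exactly one set $\Lambda_{s_n}$. We call $(s_n)$ the {\it itinerary} of $y$. For $y\in\Lambda$ it is defined for all $n\geq0$.

\begin{lem}\label{itin}
Suppose $\omega(y)\subset\Lambda$ and the itinerary of $y$ is eventually periodic for every partition. Then $\pi(\omega(y))$ is a cycle or an adding machine. If in addition $y\in\Lambda$ and these itineraries are periodic, then $\pi(y)\in\pi(\omega(y))$.
\end{lem}

\begin{proof}
Fix a partition, and let $m$ be the least eventual period of the itinerary. Each point of $\omega(y)$ has as its itinerary one of the $m$ shifts of a periodic sequence. Itineraries are constant on components of $\Lambda$. So $\pi(\omega(y))$ splits into $m$ disjoint compact sets which are cyclically permuted, each lying in one $\pi(\Lambda_i)$. This proves the first claim. Under the additional hypothesis, $y$ and some point of $\omega(y)$ lie in the same $\Lambda_i$, for every partition.
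\end{proof}

\section{Marker Words}

In this section, we work with words over a finite alphabet. The length of $u$ is $|u|$, and $s[a,b]$ stands for $s_a\cdots s_b$. A word is {\it recurrent} in an infinite sequence if it occurs there infinitely often.

\begin{defi}
Words $u_0,u_1,\dots$ form a (finite or infinite) marker sequence if $u_0$ is a single letter and

(M1) two different occurrences of $u_k$, in any word, start at least $|u_k|/2$ apart;

(M2) $u_{k+1}$ begins and ends with $u_k$, and contains exactly three occurrences of $u_k$.
\end{defi}

By (M1), the first and the third of these occurrences are disjoint. In particular, $|u_k|\geq2^k$.

\begin{lem}\label{marker}
If the sequence $\mathbf s$ is not eventually periodic, then one of the following holds.

A. There is an infinite marker sequence of words recurrent in $\mathbf s$.

B. There are a marker sequence $u_0,\dots,u_k$ and arbitrarily long recurrent words which end with $u_k$ and contain no other occurrence of it.
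\end{lem}

\begin{proof}
Let $u_0$ be a recurrent letter, and suppose that recurrent words $u_0,\dots,u_k$ have been chosen. If the gaps between the occurrences of $u_k$ in $\mathbf s$ are unbounded, then B holds, because there are finitely many words of each length.

Otherwise, cut $\mathbf s$ at the start of each occurrence of $u_k$. Only finitely many different blocks appear; they are the return words of \cite{D}. Since $\mathbf s$ is not eventually periodic, there are blocks $w\neq w'$ such that $w$ is followed by $w'$ infinitely often. Then $u_{k+1}=ww'u_k$ is recurrent and satisfies (M2). The occurrences of $u_k$ in it start at $0$, $|w|$ and $t=|ww'|$.

We have $|u_{k+1}|=t+|u_k|\leq2t$. So if (M1) fails for $u_{k+1}$, this word has a period $q$ with $0<q<t$. Then $u_k$ occurs in it at $q$ and at $t-q$. Hence $q=t-q=|w|$, which gives $w=w'$, a contradiction.
\end{proof}

Now fix a marker sequence and an arbitrary word $s[0,n]$. Let $b_k(a)$ be the last position of the first occurrence of $u_k$ in $s[a,n]$, if there is one. A set of indices is {\it compatible at $e$} if, for any two of its elements $j<j'\leq e$, the word $s[j',e]$ is a prefix of $s[j,e]$.

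\begin{lem}\label{mult}
Let $b=b_k(a)$, and let $a_i=b-|u_i|+1$ for $0\leq i\leq k$.

1. A subset of $[a,a_i]$ which is compatible at $b$ has at most $3(k-i)+1$ elements.

2. Suppose $i\leq k-2$ and $e=b_{k-1}(a_i)$ exists. Then $e>b$, and a subset of $[a,a_i]$ which is compatible at $e$ has at most $7$ elements.
\end{lem}

\begin{proof}
If a word ends with $u$, then each proper prefix contains strictly fewer occurrences of $u$. So in a compatible set, the indices $j$ for which $s[j,e]$ ends with $u$ give distinct numbers of occurrences of $u$.

1. For $j\in[a,a_k]$, the word $s[j,b]$ ends with $u_k$ and contains it exactly once. For $j\in[a_{l+1},a_l]$, it ends with $u_l$ and contains it at most three times.

2. We have $e>b$ because $|u_{k-1}|>|u_i|$. The set is also compatible at $b$, so it has at most one element in $[a,a_k]$. For $j\in[a_k,a_i]$ the word $s[j,e]$ ends with $u_{k-1}$. It therefore suffices to show that $u_{k-1}$ occurs at most six times in $s[a_k,e]$. Three occurrences lie in $s[a_k,b]=u_k$, and exactly one starts at or after $a_i$. The others contain the position $b$, so there are at most two of them by (M1).
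\end{proof}

\section{Trimmed Pieces and A Priori Bounds}

In this section, $f$ is any rational map of degree $d\geq2$, and $\Lambda_1,\dots,\Lambda_\ell$ are any disjoint compact sets. A number $\varepsilon>0$ is {\it admissible} if:

$\bullet$ the sets $\Lambda_i$ are more than $10\varepsilon$ apart, and $6\varepsilon<\diam J(f)$;

$\bullet$ each disk of radius $3\varepsilon$ contains at most one critical value of $f$;

$\bullet$ such a disk, its image and the components of its preimage have diameter less than $1/2$.

All small numbers are admissible, and we fix one. Let $Z$ be a continuum meeting $J(f)$. We say that $Z$ {\it follows} the word $s[0,n]$ if
$$\diam f^j(Z)\leq\varepsilon\quad\text{and}\quad\sigma(f^j(Z),\Lambda_{s_j})\leq\varepsilon,\qquad0\leq j\leq n.$$
Our goal here is the following estimate.

\begin{thm}\label{key}
Suppose the sequence $\mathbf s\in\{1,\dots,\ell\}^{\mathbb N}$ is not eventually periodic, and let $\delta>0$. Then there is a word $u$, recurrent in $\mathbf s$, such that every continuum following a word that ends with $u$ has diameter less than $\delta$.
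\end{thm}

\subsection{Trimmed pieces}
Let $Z$ follow $s[0,n]$, and choose $z\in Z\cap J(f)$. Suppose we are given $b\leq n$ and radii $r(j,b)\in(2\varepsilon,3\varepsilon]$ for $j\leq b$. For $a\leq b$, the {\it trimmed piece} $Q[a,b]$ is the component containing $f^a(Z)$ of the set
$$\{x;\ \sigma(f^{j-a}(x),z_j)<r(j,b)\text{ for }a\leq j\leq b\}.$$

Let $\widetilde Q_j$ be the component of $f^{-1}(Q[j+1,b])$ containing $z_j$. Then $Q[j,b]$ is a component of $\widetilde Q_j\cap D(z_j,r(j,b))$. If $Q[j+1,b]$ is a topological disk, so is $\widetilde Q_j$, since at most one critical value is involved. Then so is $Q[j,b]$, being a component of the intersection of two simply connected domains in a hemisphere. Thus all trimmed pieces are topological disks.

Say that a point $x$ {\it reads} the word $w_0\cdots w_m$ if $\sigma(x_i,\Lambda_{w_i})\leq5\varepsilon$ for $0\leq i\leq m$. Every point of $Q[j,b]$ reads $s[j,b]$. Of two words read by the same point, one is a prefix of the other. Therefore:
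\begin{equation}\label{read}
\text{for each point $x$, the set }\{j;\ x\text{ reads }s[j,e]\}\text{ is compatible at }e.
\end{equation}

The map $f:Q[j,b]\to Q[j+1,b]$ need not be proper. We complete it abstractly.

\begin{lem}\label{complete}
Let $a\leq a'\leq b$. There are topological disks $U_j\supset Q[j,b]$ for $a\leq j\leq a'$, with $U_{a'}=Q[a',b]$, and proper holomorphic maps $F_j:U_j\to U_{j+1}$ of degree at most $d$, such that $F_j=f$ on $Q[j,b]$. Every critical value of $F_j$ is a critical value of $f$ lying in $Q[j+1,b]$.
\end{lem}

\begin{proof}
Suppose $U_{j+1}$ is constructed. If $f:\widetilde Q_j\to Q[j+1,b]$ is conformal, let $U_j$ be a copy of $U_{j+1}$. Otherwise this map is a cyclic covering branched over a single point $v$. In that case let $F_j:U_j\to U_{j+1}$ be the cyclic covering of the same degree branched over $v$. In both cases we can identify $F_j^{-1}(Q[j+1,b])$ with $\widetilde Q_j$ so that $F_j=f$ there.
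\end{proof}

The next lemma measures the cost of trimming. Put $D_M=d^{(2d-2)M}$.

\begin{lem}\label{cost}
In Lemma \ref{complete}, suppose that every subset of $[a,a']$ compatible at $b$ has at most $M$ elements. Then $F=F_{a'-1}\circ\cdots\circ F_a$ has degree at most $D_M$. Let $E\Subset Q[a,b]$ be connected, and let $\Delta>0$ satisfy
$$\sigma(f^{j-a}(x),z_j)\leq r(j,b)-\Delta,\qquad x\in E,\ a\leq j\leq a'.$$
Then
$$W(E,Q[a,b])\leq W(E,U_a)+4\pi MD_M\Delta^{-2}.$$
If $a'=b$, the term $W(E,U_a)$ may be omitted.
\end{lem}

\begin{proof}
By (\ref{read}), no point lies in more than $M$ of the pieces $Q[j,b]$, $a\leq j\leq a'$. As $f$ has at most $2d-2$ critical values, we get $\deg F\leq D_M$. In particular, $f^{j-a}$ is at most $D_M$-to-one on $Q=Q[a,b]$ for $j\leq a'$.

For $a\leq j\leq a'$ and $x\in Q$, set
$$\chi_j(x)=\min\big\{1,\ \big(r(j,b)-\sigma(f^{j-a}(x),z_j)\big)/\Delta\big\}.$$
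These functions equal $1$ on $E$. By the conformal invariance of the Dirichlet integral,
$$\sum_j\int_Q|\nabla\chi_j|^2\leq D_M\Delta^{-2}\sum_j\operatorname{area}(Q[j,b])\leq4\pi MD_M\Delta^{-2}.$$

Let $u$ be a test function for $W(E,U_a)$, and let $\widetilde u=\min\{u,\chi_a,\dots,\chi_{a'}\}$ on $Q$. At a point $x\in\partial Q$, either some $\chi_j$ tends to $0$, or $f^{a'-a}(x)\in\partial Q[a',b]$. In the latter case, a sequence in $Q$ converging to $x$ leaves every compact subset of $U_a$, so $u$ tends to $0$ along it. Thus $\widetilde u$ is a test function for $W(E,Q)$. Its energy is at most the sum of the energies of $u$ and the $\chi_j$. If $a'=b$, the first alternative always holds and $u$ is not needed.
\end{proof}

\subsection{A priori bounds}
We fix constants depending only on $d$: an integer $p\geq\max\{2,16C_0D_7^2\}$, and $\theta\in(0,1)$ with $\theta^{2p}=1/2$.

Let $u_0,\dots,u_{K+1}$ be a marker sequence. Define
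$$\Delta_i=\varepsilon(1-\theta)\theta^{K-i},\qquad r_0=3\varepsilon,\qquad r_{i+1}=r_i-\Delta_i\qquad(0\leq i\leq K).$$
The $\Delta_i$ increase with $i$ and their sum is less than $\varepsilon$, so $r_i\in(2\varepsilon,3\varepsilon]$. For each $b$ with $s_b=u_0$, we set
$$r(j,b)=r_i,\quad\text{where $i\leq K+1$ is maximal such that $u_i$ occurs in }s[j,b].$$
With these radii, $Q[a,b']\subset Q[a,b]$ whenever $b'\geq b$. Write $Q_k(a)=Q[a,b_k(a)]$.

\begin{lem}\label{gap}
Let $k\leq K$, $b=b_k(a)$ and $b'=b_{k+1}(a)$. Then $u_k$ occurs in $s[b+1,b']$. If $a\leq j\leq b$ and $r(j,b)=r_i$, then $r(j,b')\leq r(j,b)-\Delta_i$. In particular, $Q_{k+1}(a)\Subset Q_k(a)$.
\end{lem}

\begin{proof}
Consider the occurrence of $u_{k+1}$ ending at $b'$. Its first copy of $u_k$ ends at or after $b$, so its third copy starts after $b$. This proves the first claim, and the second when $i<k$. If $i=k$, then $s[j,b']$ contains this whole occurrence of $u_{k+1}$. The case $i>k$ cannot arise, because $b<b'$.
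\end{proof}

Let $W_k$ be the supremum of $W(Q_{k+1}(a),Q_k(a))$, taken over all choices of $Z$, $z$, $s[0,n]$ and $a$ for which $b_{k+1}(a)$ exists.

\begin{pro}\label{bounds}
There is a constant $C$, depending only on $d$, such that $W_k\leq C\Delta_k^{-2}$ for $0\leq k\leq K$. In particular, $W_K\leq W_*:=C\varepsilon^{-2}(1-\theta)^{-2}$, a bound independent of $K$.
\end{pro}

\begin{proof}
Let $b=b_k(a)$, $b'=b_{k+1}(a)$ and $E=Q[a,b']$. The constants $C_1,C_2$ below depend only on $d$.

\textbf{Step 1.} {\it If $k<p$, then $W_k\leq C_1\Delta_k^{-2}$.}

Apply Lemma \ref{cost} with $a'=b$, $M=3p+1$ and $\Delta=\Delta_0$. This is allowed by Lemmas \ref{mult} and \ref{gap}. It remains to note that $\Delta_0^{-2}\leq2\Delta_k^{-2}$.

\textbf{Step 2.} {\it If $k\geq p$ and $W'=\max_{k-p\leq i<k}W_i$, then $W_k\leq W'/4+C_2\Delta_{k-p}^{-2}$.}

Let $a'=b-|u_{k-p}|+1$, so that $b_{k-p}(a')=b$. By Lemma \ref{gap}, $b_k(a')$ exists and is at most $b'$. Put
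$$V=Q_{k-p}(a')=Q[a',b],\qquad B'=Q_{k-1}(a'),\qquad B=Q_k(a').$$
There are $p$ nested annuli between $B$ and $\partial V$. By the Gr\"otzsch inequality,
$$W(B,V)\leq W'/p,\qquad\text{and also}\quad W(B,B')\leq W'.$$

Let $F:U_a\to V$ be the map of Lemma \ref{cost}. By Lemma \ref{mult} we may take $M=3p+1$, so $\deg F\leq D_{3p+1}$. Since $F(E)\subset Q[a',b']\subset B$, there are components $A\subset A'$ of $F^{-1}(B)$ and $F^{-1}(B')$ which contain $E$.

We claim that $\deg F|_{A'}\leq D_7$. Let $A'_j\subset U_j$ be the successive images of $A'$. They are topological disks. The map $F_{j-1}:A'_{j-1}\to A'_j$ is conformal unless some critical value $v$ of $f$ lies in $A'_j\cap Q[j,b]$. The images of such a $v$ under the maps $F_j,F_{j+1},\dots$ are its images under $f$. So $v$ reads $s[j,a']$ and $f^{a'-j}(v)\in B'$. Hence $v$ reads $s[j,e]$, where $e=b_{k-1}(a')$. By (\ref{read}) and the second part of Lemma \ref{mult}, each critical value does so for at most $7$ indices $j\in[a,a']$. The claim follows.

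Now (\ref{KL}) and the choice of $p$ give
$$W(E,U_a)\leq W(A,U_a)\leq\max\{C(D_{3p+1}),\ W'/4\}.$$
For $j\leq a'$ the word $s[j,b]$ contains $u_{k-p}$. By Lemma \ref{gap}, we can apply Lemma \ref{cost} with $\Delta=\Delta_{k-p}$. As $\Delta_{k-p}<1$, this completes Step 2.

\textbf{Step 3.} {\it Induction.}

Let $C=\max\{C_1,4C_2\}$. Suppose $k\geq p$ and the bound holds for all smaller indices. Then $W'\leq C\Delta_{k-p}^{-2}$. Because $\Delta_{k-p}^{-2}=2\Delta_k^{-2}$, Step 2 yields $W_k\leq(C/2+2C_2)\Delta_k^{-2}\leq C\Delta_k^{-2}$.
\end{proof}

\noindent\textit{Proof of Theorem \ref{key}.}
We first find a constant $W$ such that, for every $N$, there is a recurrent word $u$ with the following property:

$(*)$ \ if $Z$ follows a word ending with $u$, then $W(Z,Q[0,b])\leq W$ for some trimmed piece $Q[0,b]$ with $b\geq N$.

We treat the two cases of Lemma \ref{marker}.

\textbf{Case A.} Take $K$ with $2^K>N$, and $u=u_{K+1}$. Since $Z\subset Q_{K+1}(0)$, Proposition \ref{bounds} gives $W(Z,Q_K(0))\leq W_*$.

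\textbf{Case B.} Take a recurrent word $u$ with $|u|>N$, which ends with $u_k$ and contains it only once. Let $s[\alpha,b]$ be the first occurrence of $u$ in the word followed by $Z$. A set compatible at $b$ has at most one element $j\in[0,\alpha]$, because each such $s[j,b]$ ends with $u$ and contains it once. It has at most $3k+1$ elements in $[\alpha,b]$ by Lemma \ref{mult}, because $b=b_k(\alpha)$. Take all radii equal to $3\varepsilon$, and apply Lemma \ref{cost} with $a=0$, $a'=b$, $E=Z$, $\Delta=\varepsilon$ and $M=3k+2$. The resulting bound does not depend on $N$.

Now choose $\rho$ by Lemma \ref{ball} for $\delta$ and $W$. Then choose $N$ by (F2), and $u$ by $(*)$. Suppose that $Z$ follows a word ending with $u$ and $\diam Z\geq\delta$. Then $D(z,\rho)\subset Q[0,b]$, so
$$J(f)\subset f^b(Q[0,b])\subset D(z_b,3\varepsilon).$$
This contradicts the admissibility of $\varepsilon$. \hfill$\Box$

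\begin{cor}\label{point}
If a non-degenerate continuum follows every initial word of a sequence $\mathbf s$, then $\mathbf s$ is eventually periodic.
\end{cor}

\section{Expansion on the Julia Set}

In this section, we draw the dynamical consequences of Theorem \ref{key}.

\subsection{Contracted continua}

\noindent\textit{Proof of Theorem \ref{wander}.}
Let $y\in X$ and $\Lambda=\omega(X)=\omega(y)$. Take any partition of $\Lambda$ and an admissible $\varepsilon$. For large $m$, the non-degenerate continuum $f^m(X)$ follows every initial word of the itinerary of $y_m$. This itinerary is eventually periodic by Corollary \ref{point}. Now apply Lemma \ref{itin}. \hfill$\Box$

\subsection{Invariant sets without critical points}
Theorem \ref{hyp} is the case $Y=\Lambda$ of the next result.

\begin{pro}\label{hyper}
Let $\Lambda$ be tame. Let $Y\subset J(f)$ be a compact forward invariant set with no critical or parabolic point. If every point of $Y\setminus\Lambda$ is shrinking, then $Y$ is hyperbolic.
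\end{pro}

\begin{proof}
By compactness, it is enough to show that $\sup_n\|Df^n(y)\|=\infty$ for each $y\in Y$. Let $\delta>0$ be smaller than the distance from $Y$ to the critical points. Consider the following property.

$(**)$ \ There are $m$, a small $\rho>0$, and infinitely many $n$ such that the pullbacks of $D(y_n,\rho)$ to $y_m,\dots,y_n$ all have diameter less than $\delta$.

These pullbacks contain no critical point, so they are conformal. If $\|Df^n(y)\|$ were bounded, the Koebe theorem would give a fixed neighborhood of $y_m$ which $f^{n-m}$ maps into $D(y_n,\rho)$ for infinitely many $n$. This contradicts (F2). So $(**)$ suffices. There are three cases.

\textbf{Case 1: $\omega(y)\not\subset\Lambda$.} Then $\omega(y)$ contains a shrinking point. By (F1), this point has a neighborhood all of whose pullbacks have diameter less than $\delta$. So $(**)$ holds.

\textbf{Case 2: $\omega(y)\subset\Lambda$, and some itinerary of $y$ is not eventually periodic.} Take an admissible $\varepsilon$ for that partition. We may assume $\delta\leq\varepsilon$. Let $u$ be given by Theorem \ref{key}, and let $m$ be such that $\sigma(y_j,\Lambda)\leq\varepsilon$ for $j\geq m$. By (F1), there is $\rho$ such that pullbacks of closed disks of radius $\rho$ by at most $|u|$ iterates have diameter less than $\delta$.

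Let $n\geq m+|u|$ be the last position of an occurrence of $u$ in the itinerary. Let $Z_j$ be the pullback of $\overline{D(y_n,\rho)}$ to $y_j$. Suppose $\diam Z_j\geq\delta$ for some $j\in[m,n]$, and take $j$ maximal. Then $j<n-|u|$. Choose a subcontinuum of $Z_j$ which contains $y_j$ and has diameter exactly $\delta$. It follows $s[j,n]$, and this word ends with $u$, contrary to Theorem \ref{key}. So $(**)$ holds.

\textbf{Case 3: $\omega(y)\subset\Lambda$, and all itineraries of $y$ are eventually periodic.} By Lemma \ref{itin} and (T2), $\omega(y)$ lies in a cycle of components of $\Lambda$. Since $\omega(y)\subset Y$ contains no parabolic point, this cycle is a hyperbolic set by (T1). The orbit of $y$ avoids the critical points, so $\|Df^n(y)\|\to\infty$.
\end{proof}

\subsection{Growth of continua}
A continuum $X\subset J(f)$ is {\it $\varepsilon$-stable} if $\diam f^n(X)\leq\varepsilon$ for all $n\geq0$. In Kato's terminology \cite{K}, the next proposition says that $f|_{J(f)}$ is positively continuum-wise expansive.

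\begin{pro}\label{cw}
Suppose $N(f)$ is contained in a tame set $\Lambda$. Then there is $\varepsilon>0$ such that every $\varepsilon$-stable continuum is a point.
\end{pro}

We need a topological lemma.

\begin{lem}\label{inj}
If $\varepsilon$ is small enough, then $f$ is injective on every $\varepsilon$-stable continuum which contains no critical point.
\end{lem}

\begin{proof}
We first show that an $\varepsilon$-stable continuum $X$ does not separate the sphere. Otherwise, for $x\in X$, it has a complementary component $G\subset\overline{D(x,\varepsilon)}$. We have $\partial f^n(G)\subset f^n(X)$, and images of small disks are small. By induction, $f^n(G)\subset\overline{D(x_n,\varepsilon)}$ for all $n$. So the iterates are normal on $G$, and $G$ is a Fatou component. By Sullivan's theorem, some periodic Fatou component has diameter at most $2\varepsilon$. There are finitely many periodic components, so this is impossible for small $\varepsilon$.

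For small $\varepsilon$, the continuum $X$ lies in one of finitely many charts in which $f$ is the map $\zeta\mapsto\zeta^k$ of the unit disk. Suppose $k>1$. Then $f(X)$ is a non-separating continuum which omits $0$. Hence it lies in a simply connected subdomain of the punctured disk, and $f$ is injective on $X$.
\end{proof}

\noindent\textit{Proof of Proposition \ref{cw}.}
There are three steps.

\textbf{Step 1.} {\it Choice of the partition and of $\varepsilon$.}

By (T1), a critical point $c\in\Lambda$ does not lie in a periodic component. By Lemma \ref{itin} and (T2), its itinerary is not periodic for some partition, and hence for all finer ones.

Each parabolic periodic point is a component of $\Lambda$, by (T1). By the Leau-Fatou Flower Theorem, these finitely many points have a neighborhood $G$ such that any point of $J(f)$ whose orbit stays in $G$ is one of them.

We can thus choose a partition $\Lambda_1,\dots,\Lambda_\ell$ and an admissible $\varepsilon_1$ with the following properties, where $\Lambda_i^+$ is the closed $\varepsilon_1$-neighborhood of $\Lambda_i$:

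(a) every critical point in $\bigcup_i\Lambda_i^+$ belongs to $\Lambda$ and has a non-periodic itinerary;

(b) if $\Lambda_i$ contains a parabolic periodic point, then $\Lambda_i^+\subset G$.

The points of $J(f)$ at distance at least $\varepsilon_1/2$ from $\Lambda$ form a compact set $H$ of shrinking points. Choose $\varepsilon<\varepsilon_1/2$ so that Lemma \ref{inj} applies, and so that the pullbacks of $D(x,2\varepsilon)$ shrink uniformly for $x\in H$.

\textbf{Step 2.} {\it A non-degenerate $\varepsilon$-stable continuum $X$ is eventually mapped into a hyperbolic set $Y$.}

If $f^n(X)$ met $H$ for infinitely many $n$, then $X$ would be a point. So after replacing $X$ by an image, we have $f^n(X)\subset\Lambda^+_{s_n}$ for all $n$. By Corollary \ref{point}, and after a further replacement, the sequence $\mathbf s=(s_n)$ is periodic. Let
$$Y=\{y\in J(f);\ \text{there is $i\geq0$ such that }y_n\in\Lambda^+_{s_{n+i}}\text{ for all }n\geq0\}.$$
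This set is compact and forward invariant, and it contains $X$. By (a), it contains no critical point. If it contained a parabolic periodic point, then $Y\subset G$ by (b), and $Y$ would be finite. Hence $Y$ is hyperbolic by Proposition \ref{hyper}.

\textbf{Step 3.} {\it Every $\varepsilon$-stable continuum in $Y$ is a point.}

Choose an iterate $g$ of $f$ and $r>0$ such that $\sigma(g(x),g(y))\geq\frac32\sigma(x,y)$ for all $x,y\in Y$ with $\sigma(x,y)\leq r$. The family $\mathcal X$ of $\varepsilon$-stable continua in $Y$ is forward invariant and compact in the Hausdorff metric. By Lemma \ref{inj}, $g$ is injective on each member.

By compactness there is $r'>0$ with the following property: if $x,y$ lie in one member of $\mathcal X$ and $\sigma(g(x),g(y))\leq r'$, then $\sigma(x,y)\leq r$. For such $x,y$ we have $\sigma(x,y)\leq\frac23\sigma(g(x),g(y))$.

Cover the sphere by $L$ sets of diameter at most $r'$. Their preimages under $g^n$ cut any $X\in\mathcal X$ into at most $L$ sets of diameter at most $(2/3)^nr'$. Since $X$ is connected, $\diam X\leq L(2/3)^nr'$ for every $n$. \hfill$\Box$

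\section{A Criterion of Local Connectivity}

In this section, we pass from the growth of continua to the topology of the Julia set. The arguments are of a familiar kind; compare \cite{Ma2}, \cite{TY}. We give them because no rate of shrinking is available here.

\begin{pro}\label{crit}
Suppose $f$ has no Siegel disk or Herman ring, and every $\varepsilon$-stable continuum is a point for some $\varepsilon>0$. Then:

1. Every point of $J(f)$ other than the parabolic periodic points is shrinking.

2. If $J(f)$ is connected, it is locally connected.
\end{pro}

A set has {\it property S} if, for every $\delta>0$, it is a finite union of connected sets of diameter less than $\delta$. For an open set these can be taken open. We use two results from \cite[Chapter VI]{W}. First, a simply connected domain has a locally connected boundary if and only if it has property S. Second, a continuum in the sphere is locally connected if its complementary components have locally connected boundaries and, for each $\delta>0$, only finitely many of them have diameter greater than $\delta$. Note that by (F1), the preimage under $f$ of an open set with property S has property S.

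\begin{proof}
Let $T$ be a finite union of Jordan domains, namely small disks about the attracting periodic points and attracting petals at the parabolic ones. We choose it so that every orbit in the Fatou set enters $T$, so that $\overline T\cap J(f)$ consists of parabolic periodic points, and so that $f(\overline T\setminus J(f))\subset T$. Put $T_n=f^{-n}(T)$ and $\Sigma=\overline{\mathbb C}\setminus T$. Then $f^{-1}(\Sigma)\subset\Sigma$ and $\bigcap_nf^{-n}(\Sigma)=J(f)$.

\textbf{Step 1.} {\it There are $r>0$ and $\delta_n\to0$ such that $\diam Z\leq\delta_n$ for every continuum $Z$ with $f^n(Z)\subset\Sigma$ and $\diam f^n(Z)\leq r$.}

Let $\delta_n$ be the supremum of $\diam Z$ over the continua with $f^n(Z)\subset\Sigma$ and $\diam f^j(Z)\leq\varepsilon$ for all $j\leq n$. A Hausdorff limit of such continua, as $n\to\infty$, is $\varepsilon$-stable. So $\delta_n$ decreases to $0$.

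Fix $N$ with $\delta_N<\varepsilon$. By (F1), choose $r$ such that $\diam Z<\varepsilon$ whenever $\diam f^j(Z)\leq r$ for some $j\leq N$. For $Z$ as in the statement, it suffices to show that $\diam f^j(Z)<\varepsilon$ for all $j\leq n$. If not, take the largest $j$ for which this fails. Then $n-j>N$. A subcontinuum of $f^j(Z)$ of diameter exactly $\varepsilon$ shows that $\delta_{n-j}\geq\varepsilon$, which is false.

This proves assertion 1. From now on $J(f)$ is connected, so the Fatou components are simply connected. Let $\mathcal B$ be the union of the periodic ones.

\textbf{Step 2.} {\it The set $\mathcal B$ has property S.}

Cover $T_2\cap\mathcal B$ by finitely many connected open subsets of diameter at most $r$, and join each of them to $T$ by a fixed path in $\mathcal B$. Stopping paths when they first meet $\overline T$, we find $L$ with the following property. Each point of $(T_2\setminus T_1)\cap\mathcal B$ is joined to $T_1$ by a path in $\mathcal B\cap\Sigma$ made of at most $L$ subpaths of diameter at most $r$.

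Call a lift of such a path under $f^m$ an {\it $m$-step}. It lies in $\Sigma$ and has diameter at most $L\delta_m$. Each point of $\mathcal B\setminus T_{n+1}$ is joined in $\mathcal B$ to $T_{n+1}$ by a concatenation of steps whose indices are strictly decreasing and at least $n$. Let $\tau(n,n')$ be the supremum of the diameters of such concatenations with indices in $[n,n']$, and put $\tau(n,n')=0$ if $n'<n$.

Choose $n_0$ with $\delta_{n_0}\leq r/2$, and $n_1$ with $n_0L\delta_{n_1}\leq r/2$. We claim that $\tau(n_1,n')\leq r$ for all $n'$. The steps with indices below $n_1+n_0$ contribute at most $r/2$. The rest of the path is mapped by $f^{n_0}$ to a concatenation with indices in $[n_1,n'-n_0]$. By induction on $n'$, this image has diameter at most $r$. So the rest has diameter at most $r/2$ by Step 1, and the claim follows.

Applying Step 1 again, we get $\tau(n_1+k,n')\leq\delta_k$ for all $n'$. Thus every point of $\mathcal B$ is joined in $\mathcal B$ to $T_{n_1+k+1}\cap\mathcal B$ by a path of diameter at most $\delta_k$. The latter set has property S and $k$ is arbitrary, so $\mathcal B$ has property S.

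\textbf{Step 3.} {\it Conclusion.}

By Step 2 and Sullivan's theorem, every Fatou component has property S. The finitely many components of $f^{-1}(\mathcal B)\setminus\mathcal B$ lie in $\Sigma$. Cover them by $L'$ connected open subsets of diameter at most $r$.

Any non-periodic Fatou component $U$ is mapped onto one of them by some $f^n$. The intermediate images are distinct, so the degree is at most $d^{2d-2}$. By Step 1,
$$\diam U\leq L'd^{2d-2}\delta_n.$$
There are finitely many $U$ for each $n$. Hence $J(f)$ is locally connected.
\end{proof}

\section{Local Connectivity of the Julia Set}

\noindent\textit{Proof of Theorem \ref{shrink}.}
Let $\Lambda\supset N(f)$ be tame. By Propositions \ref{cw} and \ref{crit}, we only have to exclude rotation domains.

Suppose $R$ is one. The pullbacks of a small disk in $R$ along the cycle of $R$ do not shrink, so $\partial R\subset N(f)$. A component of $\partial R$ is a non-degenerate periodic continuum, so by (T1) it lies in a hyperbolic set. The orbits on the invariant curves of $R$ close to this component then have exponentially growing derivatives. This is impossible in the Fatou set. \hfill$\Box$

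\

\noindent\textit{Proof of Theorem \ref{main}.}
By Ma\~n\'e's theorem, $N(f)\subset\Omega(f)$. So Theorem \ref{shrink} applies. \hfill$\Box$

\

\noindent\textit{Proof of Corollary \ref{cantor}.}
Distinct minimal sets are disjoint. So $\Omega(f)$ is a finite disjoint union of parabolic cycles and minimal Cantor sets, and $\Omega(f)^*=\Omega(f)$. Its only cycles are the parabolic ones, which gives (T1). An adding machine is minimal, so one contained in $\Omega(f)$ would equal some $\omega(c)$. This gives (T2). \hfill$\Box$

\end{document}
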